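\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\begin{abstract}
We construct infinitely many homotopy types of simply-connected rational homology $5$-spheres with $|\Ric|\leq 4$, diameter at most $4$ and a common positive lower bound for the volume. More generally, under these bounds the second Betti number can take any value while the torsion of $H_2$ is arbitrarily large. Thus the finiteness theorem of J.~Cheeger and A.~Naber does not extend to dimension five, even if the Betti numbers are prescribed.

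The proof rests on the construction of a complete Ricci-flat orbifold, obtained by gluing a Schwarzschild metric into a family of Eguchi--Hanson metrics.
\end{abstract}

\title[Homology spheres with bounded Ricci curvature]{Rational homology spheres with bounded Ricci curvature in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Our purpose is to prove the following theorem.

\begin{theorem}\label{main}
There is a constant $v>0$ with the following property. For all integers $b,m\geq0$ and every $\eta>0$, there exists a closed simply-connected Riemannian $5$-manifold $M$ with
\[
-\eta<\Ric<4,\qquad \vol(M)>v,\qquad \diam(M)\leq4,
\]
such that $H_2(M;\Z)\cong\Z^b\oplus T$, where $T$ is a finite $2$-group containing $(\Z/2)^m$.
\end{theorem}

We write $\Mm(n,v,D)$ for the class of closed Riemannian $n$-manifolds with $|\Ric|\leq n-1$, volume greater than $v$ and diameter at most $D$. Cheeger and Naber \cite{CN} proved that $\Mm(4,v,D)$ contains finitely many diffeomorphism types. Theorem~\ref{main}, together with products with a flat torus, shows that four is the largest dimension in which this holds.

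\begin{corollary}\label{cor}
The class $\Mm(5,v,4)$ contains infinitely many homotopy types of simply-connected rational homology spheres. For each $n\geq5$ there are $v,D>0$ such that $b_2$ is unbounded on $\Mm(n,v,D)$, and such that this class contains infinitely many homotopy types with the same Betti numbers.
\end{corollary}

\begin{remark}
The constant $v$ is not explicit, since one of our estimates is proved by contradiction. The metrics in Theorem~\ref{main} are not Einstein.
\end{remark}

The torsion comes from the orbifold in our second theorem. Let $X=T^*S^2$, and let $\Z_k\subset SO(3)$ act on $X$ by rotating $S^2$ about its polar axis. Let $\gamma$ be the equator of the zero section.

\begin{theorem}\label{bubble}
For every sufficiently large $k$, the orbifold $W$ obtained from $\R\times X/\Z_k$ by a surgery on the circle $\{0\}\times\gamma/\Z_k$ carries a complete Ricci-flat metric whose tangent cone at infinity is $\R\times\R^4/\Z_{2k}$.
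\end{theorem}

Let us recall what is known about the topology of manifolds with bounded diameter and with volume bounded below. A lower bound on the Ricci curvature leaves finitely many fundamental groups, by M.~Anderson \cite{A90}, but it does not bound $b_2$, by the four-dimensional examples of G.~Perelman \cite{P}. With a two-sided bound, Anderson and Cheeger \cite{AC} proved diffeomorphism finiteness under the additional assumption $\int|\Rm|^{n/2}\leq C$. This is the assumption that was removed in \cite{CN} for $n=4$. In \cite[Section~9]{CN}, Cheeger and Naber point to examples of H.-J.~Hein and Naber with unbounded $b_3$ in dimensions at least six, and they conjecture that $b_2$ is bounded on every $\Mm(n,v,D)$. Corollary~\ref{cor} shows that this fails from dimension five on, and that assuming it would not restore finiteness.

In dimension five, C.~B\"ohm \cite{Bo} found degenerating noncollapsed sequences of Einstein metrics on fixed manifolds. Y.~Huang and T.~Ozuch \cite{HO} recently proved that the singular set of a noncollapsed limit with bounded Ricci curvature lies in countably many Lipschitz curves and points. In our examples all the topology concentrates along one circle.

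We now explain the construction. We begin with a spherical orbifold $S^5/\Gamma$, where $\Gamma\subset SU(2)$ is a large but fixed binary dihedral group. Along its singular circle we insert quotients of small Eguchi--Hanson metrics. Each of these quotients has two singular points of type $\R^4/\pm1$, which trace two parallel curves. In the quotient of $W$ by an involution, the two curves arriving from either end join each other and turn back. Hence $N$ copies of this quotient cut the two curves into $N$ circles. We resolve each circle by a bundle of Eguchi--Hanson spaces whose monodromy reverses the zero section. This creates no rational homology, but it creates at least $N-1$ independent classes modulo $2$.

There are two analytic difficulties. First, the size and the direction of an Eguchi--Hanson metric cannot vary freely along a curve in a Ricci-flat space. The obstruction is the one found by O.~Biquard \cite{Bi}. It decays like $r^{-4}$ and so just fails to be integrable, which allows us to remove it with an arbitrarily small error in the Ricci curvature. (For desingularizations with pinched Ricci curvature in dimension four, see Ozuch \cite{O}.) Second, the copies of $W$ are scaled down without bound, so $W$ must be exactly Ricci-flat. We achieve this by letting the area of the zero section grow linearly at both ends, at a rate determined by the mass of the Schwarzschild metric.

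The use of Schwarzschild metrics for surgery on short circles goes back to Anderson \cite{A92}. Complete Calabi--Yau metrics with growing Eguchi--Hanson fibers were constructed by Y.~Li \cite{L}, R.~Conlon and F.~Rochon \cite{CR}, and G.~Sz\'ekelyhidi \cite{S}. We determine the size of the fibers by a projection and a fixed point argument, as S.~Brendle and N.~Kapouleas \cite{BK} do for the Ricci flow.

\subsection{Structure of this paper.}
Section~\ref{sec2} treats the two model metrics. There we show how to resolve a singular circle, and we prove a vanishing lemma for the Schwarzschild metric. Section~\ref{sec3} contains the proof of Theorem~\ref{bubble}. In Section~\ref{sec4} we assemble the manifolds of Theorem~\ref{main} and compute their homology.

\section{Eguchi--Hanson tubes and the Schwarzschild metric in dimension 5}\label{sec2}

On symmetric $2$-tensors, let $B=\delta+\frac12d\tr$ be the Bianchi operator and $\Delta_L$ the Lichnerowicz Laplacian. The linearization of the Ricci tensor is $\Ric'=\frac12\Delta_L-\delta^*B$. For a Ricci-flat metric we have $\Delta_L=\nabla^*\nabla-2\mathring R$, $B\Ric'=0$ and $B\Delta_L=\nabla^*\nabla B$. On functions, $\Delta=-\nabla^*\nabla$.

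Write $\R^4\setminus\{0\}=(0,\infty)\times SU(2)$, with radial coordinate $r$, and put $u=r^2$. Let $\sigma_1,\sigma_2,\sigma_3$ be a left-invariant orthonormal coframe of the unit sphere, with dual frame $V_1,V_2,V_3$. For $\zeta\geq0$ define
\[
g_\zeta=\frac1w\Big(\frac{du^2}4+u^2\sigma_3^2\Big)+w(\sigma_1^2+\sigma_2^2),\qquad w=\sqrt{u^2+\zeta^2}.
\]
The metric $g_0$ is flat. For $\zeta>0$, after division by $\pm1$, we obtain the Eguchi--Hanson metric on $X$. It is hyperk\"ahler and isometric to $\zeta g_1$. The zero section $\{u=0\}$ is a round sphere of radius $\sqrt\zeta/2$. The volume form does not depend on $\zeta$, and for a function $\phi(w)$,
\begin{equation}\label{volform}
\int_X\phi=\frac{\pi^2}2\int_\zeta^\infty\phi(w)\,w\,dw.
\end{equation}
Left multiplication gives an action of $SO(3)$ which preserves the hyperk\"ahler structure and is free off the zero section. The flow of $V_3$ is an isometric action of $U(1)$. The time $\pi/2$ flow of $V_1$ extends to an isometry $j$, which is the antipodal map on the zero section.

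Let $J$ be the symmetric tensor with eigenvalue $-1$ on $\partial_u,V_3$ and $+1$ on $V_1,V_2$. Set
\[
e=\partial_\zeta g_\zeta=\zeta w^{-2}J,\qquad e_i=L_{(u/w)V_i}\,g_\zeta\quad(i=1,2).
\]
By \eqref{volform}, $\int_X|e|^2=\pi^2$. We use the following facts from \cite[Section~1]{Bi} and \cite[Section~2]{BK}. The operator $\Delta_L$ on $X$ is nonnegative, and its decaying kernel is spanned by $e,e_1,e_2$. These tensors are trace-free, divergence-free and $O(r^{-4})$. On large spheres, the leading terms of $e_1$ and $e_2$ restrict to nonzero multiples of $r^{-2}\sigma_2\sigma_3$ and $r^{-2}\sigma_1\sigma_3$. Only the multiples of $e$ are $U(1)$-invariant.

In the next lemma, all tensors live on $(\R\times X,dt^2+g_1)$ and are independent of $t$.

\begin{lemma}\label{log}
Let $S$ be a smooth $SO(3)$-invariant symmetric $2$-tensor with $BS=0$ and $\nabla^iS=O(r^{-4-i})$ for all $i$. For every $\eta>0$ there is a smooth $SO(3)$-invariant tensor $H$, compactly supported in $X$, such that $|\Ric'(H)+S|<\eta$.
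\end{lemma}

\begin{proof}
By the Fredholm theory of weighted spaces \cite{Ba}, an equation $\Delta_LH=S'$ with $S'=O(r^{-7/2})$ has a solution $H=O(r^{-3/2})$ provided that $S'$ is orthogonal to the decaying kernel. Decaying harmonic functions and $1$-forms vanish, so this kernel is spanned by $e,e_1,e_2$. Let $\bar S$ be the $L^2$ projection of $S$ onto it, and solve $\frac12\Delta_LH=\bar S-S$. The form $BH$ is harmonic and decays, so it vanishes. Therefore
\begin{equation}\label{modker}
\Ric'(H)+S=\bar S.
\end{equation}

We next show that every element of the kernel is $\Ric'$ of a tensor of quadratic growth. For a trace-free symmetric matrix $(p_{il})$, let $P=r^4\sum p_{il}\sigma_i\sigma_l$. Up to a factor, this is the quadratic term in normal coordinates of a metric whose curvature at the origin is a self-dual Weyl tensor. Hence $\Ric'(P)=0$ and $BP=0$ on $\R^4$. Cut $P$ off near the zero section and regard it as a tensor on $X$. Then $\Ric'(P)$ satisfies the hypotheses on $S$. For $o\in\{e,e_1,e_2\}$, Green's formula gives
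\[
\int_X\langle\Ric'(P),o\rangle=-3\lim_{r_0\to\infty}\int_{\{r=r_0\}}r^{-1}\langle P,o\rangle.
\]
These three numbers are nonzero multiples of $p_{33},p_{23},p_{13}$, so they can be prescribed. The claim follows from \eqref{modker} applied to $\Ric'(P)$.

We thus obtain $H_0$ with $\Ric'(H_0)+S=0$ and $\nabla^iH_0=O(r^{2-i})$ for $i\leq2$. Let $\chi$ be a cutoff function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The tensor $H=\chi(\Lambda^{-1}\log r)H_0$ satisfies $|\Ric'(H)+S|\leq C/\Lambda$. Take $\Lambda$ large and average over $SO(3)$.
\end{proof}

We keep this cutoff function $\chi$ for the rest of the paper.

\begin{definition}
Let $\zeta(t)$ be a positive $C^2$ function on an interval $I$. Let $\omega\in C_c^\infty(I)$, and assume that $\zeta$ is constant near the support of $\omega$. Fix $V\in\operatorname{span}(V_1,V_2)$ and put $Z=(u/w)V$. The \emph{tube} $G_{\zeta,\omega}$ is the metric on $I\times X$ which induces $g_{\zeta(t)}$ on the fibers and has $\partial_t-\omega Z$ as their unit normal. We write $G_\zeta=G_{\zeta,0}=dt^2+g_{\zeta(t)}$.
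\end{definition}

As $\zeta\to0$ in $C^2$, the tube converges in $C^2$, away from $\{u=0\}$, to a flat metric on $I\times\R^4/\pm1$. Parallel transport along the axis of this flat metric is the flow of $V$ for time $-\int\omega$.

\begin{lemma}\label{tube}
Let $I$ be compact. Suppose that $z_\lambda\to z$ in $C^2(I)$ as $\lambda\to0$, where $z$ is smooth and positive, and that all these functions are constant near the support of $\omega$. Given $\eta>0$, there are $SO(3)$-invariant tensors $H_\lambda$ such that $|\Ric(G_{\lambda z_\lambda,\omega}+H_\lambda)|<\eta$ for small $\lambda$. They are supported in $\{w\leq C\lambda\}$, vanish on intervals where $z'=\omega=0$, and satisfy
\begin{equation}\label{Hbound}
|\nabla^iH_\lambda|\leq C\lambda^{1-i/2}\qquad(i=0,1,2),
\end{equation}
with $C$ independent of $\lambda$.
\end{lemma}

\begin{proof}
The second fundamental form of the fibers is $K=\frac12(\zeta'e-\omega L_Zg_\zeta)$, which is trace-free and divergence-free. By the Gauss, Codazzi and Riccati equations, $\Ric=-|K|^2dt^2-\dot K$, where $\dot K$ is the normal derivative of the shape operator. For $\omega=0$ this reads
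\begin{equation}\label{rictube}
\Ric(G_\zeta)=-\frac{\zeta^2\zeta'^2}{w^4}\,dt^2-\frac12\Big(\frac{\zeta\zeta''+\zeta'^2}{w^2}-\frac{2\zeta^2\zeta'^2}{w^4}\Big)J.
\end{equation}
In general, identify each fiber with $(X,g_1)$ by scaling and its unit normal with $\partial_t$. The Ricci endomorphism then takes the form
\[
(\zeta'/\zeta)^2S_1+(\zeta''/\zeta)S_2+\omega^2S_3+\omega'S_4,
\]
where the $S_l$ are fixed invariant tensors with $\nabla^iS_l=O(r^{-4-i})$. For smooth $\zeta=\lambda z$, the rescaled tubes converge to $dt^2+g_1$ as $\lambda\to0$. Passing to the limit in the contracted Bianchi identity shows that $B$ annihilates the above combination. Its four coefficients can be varied independently at a given point, so $BS_l=0$ for each $l$.

Apply Lemma~\ref{log} to $S_l$, with a sufficiently small error, to obtain $H_l$. Under the same identification define the endomorphism field
\[
H_\lambda=\lambda z_\lambda\big((z'/z)^2H_1+(z''/z)H_2+\omega^2H_3+\omega'H_4\big).
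\]
A derivative along a fiber costs a factor $\lambda^{-1/2}$, while a normal derivative costs a bounded factor. This gives \eqref{Hbound}. It also shows that the Ricci tensor of the corrected metric differs by $o(1)$ from the corresponding combination of the tensors $\Ric'(H_l)+S_l$.
\end{proof}

We can now resolve a singular circle with either monodromy.

\begin{lemma}\label{resolve}
Let $O$ be a closed oriented $5$-orbifold with a $C^2$ metric satisfying $-\eta<\Ric<4$. Let $c$ be a circle component of the singular set, with transverse model $\R^4/\Gamma$, where $-1\in\Gamma\subset SU(2)$. Put $\bar\Gamma=\Gamma/\pm1$. Each of the following changes can be made in an arbitrarily small tubular neighborhood $U$ of $c$, preserving $-\eta<\Ric<4$.
\begin{enumerate}
\item The metric can be made flat near $c$.
\item The set $U$ can be replaced by a bundle over $c$ with fiber $X/\bar\Gamma$, whose monodromy acts on the class of the zero section by a prescribed sign.
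\end{enumerate}
Here we also allow a $C^2$-small smoothing of the metric. The increase in diameter and the loss of volume are arbitrarily small.
\end{lemma}

\begin{proof}
(1) Smooth the metric $g$. The circle $c$ is a geodesic. In Fermi coordinates $g-\bar g$ vanishes to second order along $c$, where $\bar g$ is the flat metric defined by the normal connection. Put $\phi=\chi(-\Lambda^{-1}\log r)$. The metric $\bar g+\phi(g-\bar g)$ is flat near $c$, and its Ricci tensor is $\phi\Ric(g)+O(1/\Lambda)$.

(2) After (1), a neighborhood of $c$ is a flat mapping torus. Its holonomy is the product of a left multiplication normalizing $\Gamma$ and a right multiplication. Every right multiplication is the product of an element of $U(1)$ and the time one flow of some $V\in\operatorname{span}(V_1,V_2)$. The same holds with the coset $jU(1)$ in place of $U(1)$. Thus the holonomy is the product of such a flow and an isometry $\psi$ of $X/\bar\Gamma$, and we may choose whether $\psi$ preserves or reverses the orientation of the zero section.

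Take a tube with constant $\zeta=\lambda$ and $\int\omega=-1$, and correct it by Lemma~\ref{tube}. Divide by $\bar\Gamma$ and identify the two ends by $\psi$. Away from the zero sections, the result converges in $C^2$ to the given flat metric as $\lambda\to0$. We join the two metrics by a fixed cutoff, with a Ricci error that tends to zero.

Every point of the new piece is close to the complement of $U$. Since $c$ has codimension four, the intrinsic diameter of that complement is at most $\diam(O)+o(1)$ as $U$ shrinks. This proves the last assertion.
\end{proof}

Our second model is the Riemannian Schwarzschild metric on $\R^2\times S^3$,
\[
g_S=f\,d\tau^2+f^{-1}dR^2+R^2g_{S^3},\qquad f=1-R^{-2},\quad R\geq1,\quad\tau\in\R/2\pi\Z.
\]
It is Ricci-flat. Its Lichnerowicz Laplacian is not nonnegative, so the following lemma needs an argument. Related statements appear in the perturbation theory of black holes, for example in \cite{IK}.

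\begin{lemma}\label{schw}
Let $h$ be a symmetric $2$-tensor on $(\R^2\times S^3,g_S)$ with $\Delta_Lh=0$ and $|h|=O(R^{-3/2})$. Suppose that $h$ is invariant under translations of $\tau$ and under the map $(\tau,p)\mapsto(-\tau,-p)$, $p\in S^3$. Then $h=0$.
\end{lemma}

\begin{proof}
The trace and the divergence of $h$ are harmonic and decay, so they vanish. The curvature operator is diagonal in the natural frame. The sectional curvature is $3R^{-4}$ on the $(\tau,R)$-plane, $R^{-4}$ on planes tangent to $S^3$, and $-R^{-4}$ on mixed planes. Hence on trace-free tensors $R^4\mathring R$ has the eigenvalue $5$ on $\operatorname{diag}(3,3,-2,-2,-2)$, the eigenvalue $1$ on mixed tensors, and the eigenvalues $-3$ and $-1$ on the trace-free tensors of $\R^2$ and of $S^3$.

Let $\nabla^S$ denote the covariant derivative of $g_S$ in the directions tangent to $S^3$. Using the measure of the unit sphere, set
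\[
F^2=\int_{S^3}|h|^2,\qquad
I(h)=\int_{S^3}\Big(R^2|\nabla^Sh|^2-2R^2\langle\mathring Rh,h\rangle+(1+R^{-2})|h|^2\Big).
\]
If $I(h)\geq0$ for all $R$, then $\Delta F\geq-(R^{-2}+R^{-4})F$ wherever $F>0$. The function $1/R$ satisfies this relation with equality, and $RF\to0$ at infinity. By the maximum principle,
\begin{equation}\label{crit}
I(h)\geq0\text{ for all }R\quad\Longrightarrow\quad h=0.
\end{equation}
The hypothesis holds if $h_{\tau\tau}=h_{RR}=0$, since then $\langle\mathring Rh,h\rangle\leq R^{-4}|h|^2$. It therefore suffices to prove that these two functions vanish. They are even on $S^3$, so they involve only spherical harmonics with eigenvalue $\nu=0$ or $\nu\geq8$.

Let $Y$ be an $L^2$-normalized spherical harmonic with $\nu\geq8$, and let $Y_{il}$ be its $L^2$-normalized trace-free Hessian. Consider the tensors whose nonzero components in an orthonormal frame are
\[
h_{\tau\tau}=h_1Y,\quad h_{RR}=h_2Y,\quad h_{Ri}=h_4\,\partial_iY/\sqrt\nu,\quad h_{il}=h_3Y\delta_{il}+h_5Y_{il},
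\]
where $h_1,\dots,h_5$ are functions of $R$. The orthogonal projection onto this class commutes with $\Delta_L$, so we may suppose that $h$ belongs to it. Put
\[
y=\sqrt f,\quad d=h_2-h_3,\quad n^2=h_1^2+h_2^2+3h_3^2,\quad z=(2\nu/3-2)^{1/2}h_4.
\]
The spheres have principal curvatures $y/R$. Discarding the components of $\nabla^Sh$ that take values in the trace-free tensors of $S^3$, we find
\begin{align*}
R^2\int_{S^3}|\nabla^Sh|^2\geq{}&\nu h_1^2+(\sqrt\nu h_2-2yh_4)^2+\tfrac13(3\sqrt\nu h_3+2yh_4)^2\\
&+\tfrac23(\sqrt\nu h_4-3yd)^2+2(z-yh_5)^2.
\end{align*}
Since $R^{-2}=1-f$, it follows that
\begin{align*}
I(h)\geq{}&(\nu-8+9f)n^2+6fd^2-8\sqrt\nu\,ydh_4+\tfrac23(\nu+11f)h_4^2\\
&+2(z-yh_5)^2+(4-3f)h_5^2.
\end{align*}
The second line is at least $2z^2(4-3f)/(4-f)\geq\frac{20}3(1-f)h_4^2$. Also $n^2\geq\frac34d^2$ and $\nu-8+9f\geq(\nu+1)f$. Hence
\[
I(h)\geq\tfrac34(\nu+9)(yd)^2-8\sqrt\nu\,(yd)h_4+\tfrac23(\nu+10)h_4^2\geq0,
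\]
because $(\nu+9)(\nu+10)>32\nu$. By \eqref{crit}, this part of $h$ is zero.

It remains to treat $\nu=0$. Then $h$ is a diagonal $SO(2)\times SO(4)$-invariant solution of $\Ric'(h)=0$. For a metric $d\xi^2+N(\xi)^2d\tau^2+R(\xi)^2g_{S^3}$, Ricci-flatness implies that $\kappa=R'/N$ and $\kappa_1=R^2(1-R'^2)$ are constant. Smoothness at $\{N=0\}$ gives $\kappa^2\kappa_1=1$. These relations hold to first order along $h$; denote first variations by a dot. The decay of $h$ gives $\dot\kappa=0$, and so $\dot\kappa_1=0$. The two constants determine the metric in the coordinate $R$. Thus $h$ is the Lie derivative of $g_S$ along $\dot R\,\partial_R$, and $\dot R=0$ at $R=1$. The equation $\tr h=0$ says that $R^3\dot R$ is constant. Hence $h=0$.
\end{proof}

\section{Approximate solutions and the Ricci-flat orbifold}\label{sec3}

Throughout this section $k$ is large, and the constants $C$ do not depend on $k$. We put
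\[
\ep=\frac1{2k},\qquad s=3\pi\ep^2,\qquad a(t)=\sqrt{1+s|t|},\qquad A(t)=\frac{s^{8/5}}{\sqrt t\,(1+st)},\qquad\alpha=\frac14.
\]
For a function $q$ on $[\frac14,\infty)$, let $|q|_\alpha(t)$ be its scale-invariant $C^{0,\alpha}$ norm on the points within $a(t)/8$ of $t$. Fix a nonnegative $\beta\in C_c^\infty(\frac14,1)$ with $\int\beta=1$.

\begin{definition}
An even $C^2$ function $\zeta$ on $\R$ is \emph{admissible} if $\zeta=1$ on $[0,\frac14]$ and $\zeta''=p\beta+q$ on $[\frac14,\infty)$, where $p$ is a constant with $|p-s|\leq s/4$, the function $q$ vanishes on $[\frac14,\frac12]$, and $|q|_\alpha\leq A$.
\end{definition}

The admissible functions form a convex compact subset of $C^2_{\mathrm{loc}}(\R)$. We have $\int_0^\infty A=\pi s^{11/10}$. Hence an admissible $\zeta$ is comparable to $a^2$, its derivative has a limit $s_\infty\geq s/2$ at $+\infty$, and
\begin{equation}\label{zeta}
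|\zeta'|\leq2s,\qquad|\zeta''|_\alpha\leq Cs/a,\qquad
\zeta'^2+\zeta|\zeta''|_\alpha\leq Cs\Big(\frac\zeta{1+|t|}\Big)^{1/4}.
\end{equation}

Consider $G_\zeta$ on $\R\times X/\Z_k$. The equator $\gamma$ of $(X,g_1)$ has length $\pi$, so $\{0\}\times\gamma/\Z_k$ is a closed geodesic of length $2\pi\ep$. The polar rotations act on its normal bundle by parallel transport. We therefore have Fermi coordinates $\tau\in\R/2\pi\ep\Z$ and $x=(t,x_1,x_2,x_3)$, with $\partial_{x_1}$ tangent to the zero section, in which the metric is independent of $\tau$ and equals $d\tau^2+|dx|^2+O(|x|^2)$. Let $\iota\in SO(3)$ be the half-turn about the point $\tau=0$ of $\gamma$. Then
\begin{equation}\label{iota}
\iota(\tau,t,x_1,x_2,x_3)=(-\tau,t,-x_1,-x_2,-x_3).
\end{equation}
In isotropic coordinates, the scaled Schwarzschild metric is
\begin{equation}\label{iso}
\ep^2g_S=\Big(\frac{4|x|^2-\ep^2}{4|x|^2+\ep^2}\Big)^2d\tau^2+\Big(1+\frac{\ep^2}{4|x|^2}\Big)^2|dx|^2,\qquad|x|\geq\ep/2,
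\end{equation}
where $\tau$ has the same period $2\pi\ep$. We define the orbifold $W$ and its approximate metric by
\[
g=\chi(|x|/\sqrt\ep)\,\ep^2g_S+\big(1-\chi(|x|/\sqrt\ep)\big)G_\zeta.
\]
This metric is invariant under the polar rotations, $U(1)$, $\iota$ and the reflection $t\mapsto-t$. \emph{All tensors on $W$ will be assumed to have these symmetries.}

Let $\rho$ be a positive function equal to $|x|$ in a fixed neighborhood of the surgery and comparable to $\sqrt w$ elsewhere. On balls of radius a small multiple of $\rho$, the metric has uniformly bounded $C^{2,\alpha}$ geometry after rescaling and passing to a local cover. Our weight is
\[
\mu=\rho^{-3/2}(1+|t|+\rho)^{-1/4}.
\]
Let $\|h\|_2$ be the supremum over these balls of $\mu^{-1}$ times the scale-invariant $C^{2,\alpha}$ norm of $h$. Define $\|\cdot\|_0$ in the same way, using $C^{0,\alpha}$ and the weight $\mu\rho^{-2}$. Away from the surgery we have $a\leq C\rho$ and $a\leq C(1+|t|)$, and therefore
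\begin{equation}\label{weight}
\Big(\frac\zeta{1+|t|}\Big)^{1/4}\rho^{-4}\leq C(a/\rho)^{1/4}\mu\rho^{-2}.
\end{equation}
The spare factor $(a/\rho)^{1/4}$ converts H\"older bounds at scale $a$ into H\"older bounds at scale $\rho$. By \eqref{rictube}, \eqref{zeta} and \eqref{weight}, the tube contributes $O(s)$ to $\|\Ric(g)\|_0$. On $\{\sqrt\ep\leq|x|\leq2\sqrt\ep\}$ the Ricci tensor is $O(1)$, and it vanishes further in. Thus
\begin{equation}\label{error}
\|\Ric(g)\|_0\leq C\ep^{7/4}.
\end{equation}

Integrals will be taken on the $k$-fold cover, so that each fiber is $X$. By \eqref{volform},
\begin{equation}\label{int}
\int_Xw^{-l/2}|e|\leq C_l\,\zeta^{1-l/2}\qquad(l>0).
\end{equation}
For $|t|\geq\frac14$ set $c_h(t)=\int_X\langle h,e\rangle$ and $\Pi h=\pi^{-2}c_he$. Then
\begin{equation}\label{cbound}
|c_h|\leq C\Big(\frac\zeta{1+|t|}\Big)^{1/4}\sup\frac{|h|}\mu.
\end{equation}
Fix a smooth even function $0\leq\theta\leq1$ which vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. We work with the operator
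\[
\Ll=\Delta_L+\theta\zeta^{-1}\Pi.
\]
The added term removes the approximate kernel. We will later choose $\zeta$ so that this term vanishes on our solution.

\begin{lemma}\label{linear}
For large $k$ and every admissible $\zeta$, the equation $\Ll h=S$ with $\|S\|_0<\infty$ has a unique solution with $\|h\|_2<\infty$. It satisfies $\|h\|_2\leq C\|S\|_0$.
\end{lemma}

\begin{proof}
We first prove that
\begin{equation}\label{apriori}
\sup|h|/\mu\leq C\sup\rho^2|\Ll h|/\mu
\end{equation}
whenever the left side is finite. We do this both on $W$ and for the Dirichlet problem on $\{|t|<T,\ u<T^4\}$ with $T\geq k$. If it fails, there is a sequence with $k\to\infty$ along which the left side is $1$ and the supremum on the right tends to $0$.

Let $\mu_0=u^{-3/4}(t^2+u)^{-1/8}$. On flat $\R\times\R^4$,
\[
\Delta\mu_0=\Big(-\frac3{4u}+\frac1{16(t^2+u)}\Big)\mu_0.
\]
So for a large fixed $\Lambda$, on the region $\{w\geq\Lambda\zeta\}$ the function $\mu_0$ is comparable to $\mu$ and satisfies $\Delta_g\mu_0\leq-\mu_0/(2u)$. On this region $|\Rm|\leq Ca^2\rho^{-4}$. With \eqref{weight} and \eqref{cbound} we get
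\[
|\nabla^*\nabla h|\leq\big(C\Lambda^{-1/8}+o(1)\big)\mu\rho^{-2}.
\]
Since $h$ vanishes at infinity or on the boundary, Kato's inequality and the maximum principle show that $|h|/\mu$ is bounded below at some point of $\{w\leq\Lambda\zeta\}$. Rescale the metric by the value of $\rho^{-2}$ at this point, and divide $|h|$ by the value of $\mu$. By elliptic estimates, a subsequence converges on local covers to a nonzero tensor $h_\infty$. There are three cases, according to the value of $\rho$ at the chosen points.

Case 1: $\rho/\ep$ stays bounded. Then $h_\infty$ satisfies the hypotheses of Lemma~\ref{schw}, so it vanishes.

Case 2: $\rho/\ep\to\infty$ and $\rho\to0$. The components of $h_\infty$ are harmonic functions on $\R^4\setminus\{0\}$ bounded by $C|x|^{-3/2}$. The singularity is removable, so they vanish.

Case 3: $\rho$ stays bounded below. The limit is defined on $\R\times X$, or on a half of it with Dirichlet boundary condition. A possible singularity along $\gamma$ is $O(|x|^{-3/2})$ and is removable. Thus $|h_\infty|\leq Cw^{-3/4}$ and
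\[
(-\partial_t^2+D+\theta_\infty\Pi)h_\infty=0.
\]
Here $\theta_\infty$ is either $1$ or a translate of $\theta$. The operator $D$ on $X$ is the direct sum of $\Delta_L$ and of $\nabla^*\nabla$ on functions and $1$-forms. Pairing with $e$ shows that $c=c_{h_\infty}$ is a bounded solution of $c''=\theta_\infty c$, which vanishes at the endpoint if there is one. Since $(c^2)''=2c'^2+2\theta_\infty c^2$, we get $c=0$. After an odd reflection in the Dirichlet case, $h_\infty$ is a bounded solution of $(-\partial_t^2+D)h_\infty=0$ on $\R\times X$.

By \cite[Lemma~A.1]{W}, bounded solutions of such an equation are independent of $t$ whenever $D$ is a nonnegative, formally self-adjoint, uniformly elliptic operator of second order with $C^1$-bounded coefficients, on a bundle and a manifold of bounded geometry with subexponential volume growth. So $h_\infty$ lies in the decaying kernel of $D$. Being $U(1)$-invariant, it is a multiple of $e$, and $c=0$ forces it to vanish.

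This proves \eqref{apriori}. On the bounded domains, $\Ll$ is $\nabla^*\nabla$ plus a bounded operator on $L^2$. The Fredholm alternative and \eqref{apriori} solve the Dirichlet problem, and we let $T\to\infty$. Finally, \eqref{weight} and \eqref{cbound} bound $\theta\zeta^{-1}\Pi h$ pointwise. This gives a weighted $C^1$ bound for $h$, and hence $\|\theta\zeta^{-1}\Pi h\|_0\leq C\|S\|_0$. The Schauder estimates complete the proof.
\end{proof}

We now solve the modified equation
\begin{equation}\label{modified}
2\Ric(g+h)+2\delta^*_{g+h}B_gh+\theta\zeta^{-1}\Pi h=0.
\end{equation}
It has the form $2\Ric(g)+\Ll h+Q(h)=0$. Since $\mu\leq C\ep^{-3/2}$, the quadratic remainder satisfies
\[
\|Q(h)-Q(h')\|_0\leq C\ep^{-3/2}(\|h\|_2+\|h'\|_2)\|h-h'\|_2
\]
on a ball whose radius is a small multiple of $\ep^{3/2}$. By \eqref{error} and Lemma~\ref{linear}, the contraction principle gives a unique solution in this ball, and
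\begin{equation}\label{hsize}
\|h\|_2\leq C\ep^{7/4}\leq Cs^{7/8}.
\end{equation}
By uniqueness and the Arzel\`a--Ascoli theorem, $h$ depends continuously on $\zeta$ in $C^2_{\mathrm{loc}}$. Our next lemma computes the projection of \eqref{modified} onto $e$. Its second part is the reason for the choice of $s$.

\begin{lemma}\label{project}
Let $c=c_h$, and put $\Ee=c''-\theta\zeta^{-1}c+\pi^2\zeta''$ on $[\frac14,\infty)$. Then:
\begin{enumerate}
\item $|\Ee|_\alpha\leq Cs^{1/40}A$.
\item $c'(\frac14)=\pi^2s+O(s^{9/8})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Pair the equation with $e$ over a fiber. By \eqref{rictube} and \eqref{volform},
\[
2\int_X\langle\Ric(g),e\rangle=-2\pi^2\zeta\int_\zeta^\infty\Big(\frac{\zeta\zeta''+\zeta'^2}{w^3}-\frac{2\zeta^2\zeta'^2}{w^5}\Big)dw=-\pi^2\zeta''.
\]
The term containing $\Pi$ gives $\theta\zeta^{-1}c$. The tangential part of $\Delta_Lh$ consists of $-\nabla_t^2h$, the Lichnerowicz Laplacian of the fiber, and terms of the form $K*\nabla h$, $\nabla K*h$ and $K*K*h$. The fiber Laplacian pairs to zero with $e$. By \eqref{zeta},
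\[
|K|+\rho|\nabla K|\leq Cs\rho^{-2},\qquad|\nabla_te|+a|\nabla_t^2e|\leq Csa^{-2}|e|.
\]
Using \eqref{int}, we obtain
\[
\Big|\int_X\langle\Delta_Lh,e\rangle+c''\Big|\leq Cs\|h\|_2\,t^{-1/4}\zeta^{-5/4}.
\]
Since $|Q(h)|\leq C\|h\|_2^2\mu^2\rho^{-2}$, the remainder contributes at most $C\|h\|_2^2\,t^{-1/2}\zeta^{-3/2}$. By \eqref{hsize} and $st\leq C\zeta$, both errors are at most $Cs^{13/8}t^{-1/2}\zeta^{-1}\leq Cs^{1/40}A$. Every factor above obeys the corresponding H\"older bound at scale $a$, and (1) follows.

(2) Let $\phi=1-\chi(|x|/\ep)$ near the surgery and $\phi=1$ elsewhere. Pair the equation with $\phi e$ over $\{|t|\leq\frac14\}$, where $\zeta=1$. The tensor $\Delta_L(\phi e)$ is supported in $\{\ep\leq|x|\leq2\sqrt\ep\}$, where it is $O(\ep^2|x|^{-4})$. Green's formula and \eqref{hsize} give
\[
\int\langle\Delta_Lh,\phi e\rangle=-2c'(\tfrac14)+O(\ep^{9/4}).
\]
The contribution of $Q(h)$ is $O(\ep^{-1}\|h\|_2^2)=O(\ep^{5/2})$.

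In this slab $\Ric(g)$ is supported in $\Omega=\{\sqrt\ep\leq|x|\leq2\sqrt\ep\}$. There we may replace it, with an error $O(\ep)$, by its linearization at the flat metric $g_E=d\tau^2+|dx|^2$. By \eqref{iso},
\[
\ep^2g_S=g_E+\ep^2|x|^{-2}P_0+O(\ep^4|x|^{-4}),\qquad P_0=-d\tau^2+\tfrac12|dx|^2.
\]
Since $G_\zeta$ is Ricci-flat in the slab, on $\Omega$ we have
\[
\Ric(g)=\Ric'(\chi\,\ep^2|x|^{-2}P_0)-\Ric'\big(\chi\,(G_\zeta-g_E)\big)+O(\ep),
\]
where $\chi=\chi(|x|/\sqrt\ep)$. Both linear terms are derivatives of compactly supported distributions on $\R^4$, so their total integrals vanish. On $\{|x|<\sqrt\ep\}$ the second term is $O(\ep)$. On the same set the first term equals $2\pi^2\ep^2P_0$ times the Dirac mass, because $B(|x|^{-2}P_0)=0$ and $-\Delta|x|^{-2}=4\pi^2\delta_0$.

Along $\gamma$ we have $e=d\tau^2+dx_1^2-dx_2^2-dx_3^2$, so $\langle P_0,e\rangle=-\frac32$. As $\gamma$ has length $\pi$ and $e$ varies by $O(\sqrt\ep)$ on $\Omega$,
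\[
\int_\Omega\langle\Ric(g),e\rangle=3\pi^3\ep^2+O(\ep^{5/2}).
\]
Adding the three contributions gives $c'(\frac14)=3\pi^3\ep^2+O(\ep^{9/4})$, which is (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bubble}]
Put $\vartheta(t)=1-\chi(2t)$. To an admissible $\zeta$ we associate the function determined by the new data
\[
q=\pi^{-2}\vartheta\Ee,\qquad p=\pi^{-2}\Big(c'(\tfrac14)+\int_{1/4}^1(1-\vartheta)\Ee\,dt\Big).
\]
By Lemma~\ref{project}, it is admissible when $k$ is large. This map is continuous by dominated convergence, so it has a fixed point by the Schauder--Tychonoff theorem. At the fixed point,
\[
c''-\theta\zeta^{-1}c=(1-\vartheta)\Ee-\pi^2p\beta.
\]
Integration over $[\frac14,1]$ gives $c'(1)=0$. On $[1,\infty)$ we have $c''=\theta\zeta^{-1}c$. If $c(1)\neq0$, then $|c|$ grows at least linearly, which contradicts \eqref{cbound}. Hence $c=0$ on $[1,\infty)$, and $\theta\Pi h=0$.

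Put $\hat g=g+h$ and $U=B_gh$. Then $\Ric(\hat g)+\delta^*_{\hat g}U=0$. The contracted Bianchi identity gives $\nabla^*\nabla U=\Ric(U)$ with respect to $\hat g$, at first weakly and then classically by elliptic regularity. Consequently
\[
\Delta|U|^2-\langle U,d|U|^2\rangle=2|\nabla U|^2\geq0.
\]
Since $U$ tends to zero at infinity, it vanishes. So $\hat g$ is Ricci-flat. It is complete because it is uniformly equivalent to $g$, and it is smooth in harmonic coordinates.

We record its asymptotics. Outside a compact set $\hat g=G_\zeta+h$, where
\begin{equation}\label{asym}
\begin{gathered}
|\nabla^ih|\leq Cw^{-3/4-i/2}(|t|+\sqrt w)^{-1/4}\qquad(i=0,1,2),\\
\zeta''=O(|t|^{-3/2}),\qquad\zeta'(t)\to\pm s_\infty\quad\text{as }t\to\pm\infty.
\end{gathered}
\end{equation}
Scaling the metric by $\lambda^2$ replaces $\zeta(t)$ by $\lambda^2\zeta(t/\lambda)$, which tends to $0$ locally uniformly as $\lambda\to0$. Hence the tangent cone at infinity is $\R\times\R^4/\Z_{2k}$.
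\end{proof}

\section{Resolution of the singular circles and torsion in homology}\label{sec4}

Fix once and for all a power of two, $k\geq4$, for which Theorem~\ref{bubble} holds. Let $\bar\Gamma\subset SO(3)$ be the dihedral group generated by $\Z_k$ and $\iota$. Its preimage $\Gamma\subset SU(2)$ has order $4k$. Let $\Gamma$ act on the first factor of $\R^4\times\R^2$, and let $O_0$ be the quotient of the round $5$-sphere of radius $11/10$. With $v=\pi^3/(4k)$, this orbifold satisfies
\begin{equation}\label{bounds}
-\eta<\Ric<4,\qquad\vol>v,\qquad\diam<4.
\end{equation}
Its singular set is one circle, with group $\Gamma$.

Let $O_1$ be obtained from $O_0$ by Lemma~\ref{resolve}(2), with monodromy $-1$. Let $O_2$ be obtained from $O_1$ by performing, at $N$ distinct points of the circle, the surgery which turns $\R\times X/\bar\Gamma$ into $W/\iota$. Each surgery replaces $(S^1\times D^4)/\iota$ by $(D^2\times S^3)/\iota$.

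\begin{lemma}\label{assemble}
For every $N\geq1$, the orbifold $O_2$ has a $C^2$ metric satisfying \eqref{bounds}.
\end{lemma}

\begin{proof}
Flatten $O_0$ near its singular circle, and choose $\psi$ and $V$ as in the proof of Lemma~\ref{resolve}. Cut the circle at one point to obtain an interval $I$. Choose interior points $t_1,\dots,t_N$, and choose $\omega$ supported away from them. Let $d>0$ be small. Take a function $z$ on $I$, smooth and positive away from the $t_l$, such that $z=s_\infty|t-t_l|$ for $|t-t_l|\leq5d$. We require that $z=1$ near the ends of $I$ and near the support of $\omega$.

By \eqref{asym}, $\lambda\zeta(t/\lambda)\to s_\infty|t|$ in $C^2$ on compact subsets of $\{t\neq0\}$. Define $z_\lambda$ to be $\lambda\zeta((t-t_l)/\lambda)$ for $|t-t_l|\leq3d$ and to be $z$ at distance at least $4d$ from all the $t_l$. Interpolate by a fixed cutoff in between. Then $z_\lambda\to z$ in $C^2$ on $\{t:\min_l|t-t_l|\geq d\}$. On this set, let $H_\lambda$ be given by Lemma~\ref{tube} with error $\eta'=\frac12\min(\eta,1)$.

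Near $t_l$, a translate of $\lambda^2\hat g$ has the form $G_{\lambda z_\lambda}+h_\lambda$. By \eqref{asym},
\begin{equation}\label{scaled}
|\nabla^ih_\lambda|\leq C\lambda^{7/4}w^{-3/4-i/2}(|t-t_l|+\sqrt w)^{-1/4}.
\end{equation}
We use this Ricci-flat metric for $|t-t_l|\leq d$. At distance at least $2d$ from all the $t_l$, we use the corrected tube. In between, with $\chi=\chi(|t-t_l|/d)$, we use
\[
G_{\lambda z_\lambda}+\chi h_\lambda+(1-\chi)H_\lambda.
\]
In this transition region $w$ is at least a fixed multiple of $\lambda$. So \eqref{scaled} shows that $h_\lambda$ satisfies the same bounds \eqref{Hbound} as $H_\lambda$. The curvature of the tube is $O(\lambda^{-1})$. In the Ricci tensor, the quadratic terms are therefore $O(\lambda)$, and the terms containing derivatives of $\chi$ are $O(\sqrt\lambda)$. Hence the Ricci tensor equals
\[
\chi\Ric(G_{\lambda z_\lambda}+h_\lambda)+(1-\chi)\Ric(G_{\lambda z_\lambda}+H_\lambda)+O(\sqrt\lambda),
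\]
and its norm is at most $\eta'+o(1)$.

Pass to the quotient by $\bar\Gamma$ and identify the ends by $\psi$. On $\{d\leq r\leq2d\}$ the resulting metric converges in $C^2$ to the flat one. This holds also near the $t_l$, by \eqref{scaled} and because $(\lambda z_\lambda)^2\to0$ in $C^2(I)$. We join it to the flattened metric of $O_0$ on this region. Every point of the new piece is within $Cd$ of its boundary. Taking first $d$ and then $\lambda$ small, we obtain \eqref{bounds}.
\end{proof}

Let us describe the singular set of $O_2$. The quotient $X/\bar\Gamma$ has three singular points. One is the image of the poles and has group $\Z_k\subset SU(2)$. It traces a circle in $O_2$, which we call the \emph{polar circle}. The other two are the points $\tau=0$ and $\tau=\pi\ep$ of the equator, and they have group $\pm1$.

By \eqref{iota}, the fixed set of $\iota$ in the Schwarzschild space $\R^2\times S^3$ is the product of a line in $\R^2$ with the two points $(\pm1,0,0,0)$ of $S^3$. That line is the union of the rays $\tau=0$ and $\tau=\pi\ep$. So on each side of a surgery the two equatorial curves are joined to each other. Each arc between consecutive surgeries thus carries one circle with group $\pm1$. We call these $N$ circles the \emph{equatorial circles}.

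\begin{proof}[Proof of Theorem~\ref{main}]
Take $N=b+m+1$ and give $O_2$ the metric of Lemma~\ref{assemble}. Apply Lemma~\ref{resolve} to the polar circle, with monodromy $-1$. The new fiber $X/\Z_{k/2}$ has singular points with group $\Z_{k/2}\subset SU(2)$. Apply the lemma in the same way to the circles they trace, and continue. Since $k$ is a power of two, this removes the polar singularities in finitely many steps. Then apply the lemma to the equatorial circles, with monodromy $+1$ on $b$ of them and $-1$ on the others. We obtain a closed smooth manifold $M$ which satisfies \eqref{bounds}. It remains to determine its topology. In what follows, orbifolds are regarded as topological spaces.

Step 1: the fundamental group. If a finite group acting on a simply-connected manifold or orbifold is generated by elements with fixed points, then the quotient is simply-connected \cite{Ar}. This applies to $S^5/\Z_{2k}$ and to all the fibers used above. By van Kampen's theorem, the replacements of Lemma~\ref{resolve} therefore do not change $\pi_1$.

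We have $O_2=\tilde O_2/\iota$, where $\tilde O_2$ is constructed in the same way from $S^5/\Z_{2k}$ and $W$. The surgeries in $\tilde O_2$ are ordinary surgeries on circles. Hence $\tilde O_2$ is simply-connected. Since $\iota$ has fixed points, $O_2$ is simply-connected, and so is $M$.

Step 2: homology away from the prime $2$. Use coefficients in $\Z[\frac12]$. All the groups involved are $2$-groups, so the homology of each quotient is the invariant part of the homology upstairs. In particular $H_2(O_0)=0$.

In Lemma~\ref{resolve}, the boundary of $U$ has the homology of $S^1\times S^3$, and its $H_1$ injects into that of $U$ and of the new piece. By the Wang sequence, $H_2$ of the new piece is zero for monodromy $-1$ and is $\Z[\frac12]$ for monodromy $+1$. By the Mayer--Vietoris sequence, the replacement adds this group to $H_2$ as a direct summand.

In a surgery, $\iota$ reverses the orientations of both $S^1$ and $S^3$. So $(S^1\times D^4)/\iota$ and $(D^2\times S^3)/\iota$ are acyclic, and their common boundary has $H_1=H_2=0$. The surgery does not change $H_2$. We conclude that $H_2(M;\Z[\frac12])\cong\Z[\frac12]^b$. Thus $H_2(M;\Z)\cong\Z^b\oplus T$ for a finite $2$-group $T$.

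Step 3: cohomology modulo $2$. Let $\Sigma\subset M$ be the union of the zero sections over the equatorial circles. It is a closed submanifold of codimension two with $N$ components. The complement $M\setminus\Sigma$ has a double cover, obtained from $\tilde O_2$ by resolving the polar singularities and deleting the $N$ circles fixed by $\iota$. Those circles have codimension four, so this cover is simply-connected by Step~1. Hence $\pi_1(M\setminus\Sigma)=\Z/2$. Consider the exact sequence
\[
H^1(M\setminus\Sigma;\Z/2)\longrightarrow H^2(M,M\setminus\Sigma;\Z/2)\longrightarrow H^2(M;\Z/2).
\]
The first group has dimension $1$. The second has dimension $N$, by the Thom isomorphism. So $H^2(M;\Z/2)=\operatorname{Hom}(\Z^b\oplus T,\Z/2)$ has dimension at least $N-1=b+m$. Therefore $T$ has at least $m$ cyclic summands, and it contains $(\Z/2)^m$.
\end{proof}

\end{document}
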